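\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{ques}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[Free boundary minimal disks and an isoperimetric quotient]{Free boundary minimal disks as minimizers of an isoperimetric quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the min-max width of any convex body $K\subset\R^3$ is the minimum, among closed curves $\gamma$, of $L_K(\gamma)^2/4A(\gamma)$. Here $L_K$ is the length measured with the support function of $K$ and $A$ is the least area of a spanning disk. If $K$ is smooth, the minimizers are exactly the conjugate curves of the embedded free boundary minimal disks of least area. This gives the optimal constant and all the extremal curves in the isoperimetric inequality between Euclidean area and the length of a smooth anisotropic norm on $\R^3$. One half of the result holds in every dimension: each closed curve generates a sweepout of $K\subset\R^n$ by harmonic disks whose areas are controlled by its quotient.
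\end{abstract}

\maketitle

Let $K\subset\R^n$ be a convex body, with support function $h_K(\xi)=\max_{x\in K}\langle x,\xi\rangle$. We call $K$ \emph{smooth} if $\partial K$ is $\mathcal C^\infty$ with positive definite second fundamental form. A free boundary minimal surface in $K$ is a compact connected minimal surface $\Sigma$ with $\partial\Sigma\subset\partial K$, whose outer conormal $\nu$ is the outer normal of $K$.

Such a surface is never stable, so that existence results in a general convex body look for saddle points. Struwe \cite{St} and Fraser \cite{Fr} built possibly branched disks, and Gr\"uter and Jost \cite{GJ} built an embedded one in $\R^3$. After the work of Haslhofer and Ketover \cite{HK}, Sarnataro, Stryker, Wang and Zhou \cite{SSWZ} recently obtained three embedded disks in every smooth convex body of $\R^3$. The first critical level of the area is the Almgren--Pitts \emph{width} $\omega(K)$, whose definition we recall in Section \ref{secwidth}. It is attained by a surface of least area \cite{Wa}.

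Petrides \cite{Pe} found non planar disks in ellipsoids in another way, as \emph{minimizers} of combinations of Steklov eigenvalues. In that construction the ellipsoid is one of the unknowns: it is read from the eigenvalues of the optimal metric. This suggests the following question.

\begin{ques}\label{Q1}
Given a convex body $K$, is there a minimization problem whose solutions are embedded free boundary minimal disks in $K$?
\end{ques}

For closed characteristics on convex hypersurfaces, the corresponding problem is Clarke's dual action principle \cite{Cl} (see also \cite{AO}). We show that minimal disks have a dual principle too, in which the symplectic action is replaced by the Plateau area. For a closed Lipschitz curve $\gamma:\Sp^1\to\R^n$ we set
$$L_K(\gamma)=\int_{\Sp^1}h_K(\gamma')\,d\theta,$$
$$A(\gamma)=\inf\left\{\mathrm{Area}(U)\ ;\ U:\overline\D\to\R^n\text{ Lipschitz},\ U_{|\Sp^1}=\gamma\right\}.$$
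Every norm on $\R^n$, symmetric or not, is the support function of a convex body. So these quantities raise a second question.

\begin{ques}\label{Q2}
What is the best constant in the inequality $A(\gamma)\le C\,L_K(\gamma)^2$, and what are the extremal curves?
\end{ques}

In the plane the answer is Wulff's inequality. For the Euclidean norm it is $C=1/4\pi$ in every dimension, with equality for circles (Carleman \cite{Ca}, Almgren \cite{Al}).

In $\R^3$ the two questions turn out to be the same. If $\Sigma$ is an oriented free boundary minimal disk, then $\int_{\partial\Sigma}\nu\,ds=0$. Integrating $\gamma_\Sigma'=\nu$ along $\partial\Sigma$ therefore gives a closed curve $\gamma_\Sigma$. It bounds the conjugate minimal surface, and we call it the \emph{conjugate curve} of $\Sigma$.

\begin{theo}\label{theomain}
For every convex body $K\subset\R^3$,
\begin{equation}\label{eqmain}
\omega(K)=\min_{A(\gamma)>0}\ \frac{L_K(\gamma)^2}{4A(\gamma)}.
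\end{equation}
If $K$ is smooth, then the embedded free boundary minimal surfaces of least area in $K$ are disks of area $\omega(K)$. A curve $\gamma$ is a minimizer in \eqref{eqmain} if and only if, up to translation, dilation and reparametrization, it is the conjugate curve of one of these disks $\Sigma$. In that case $\partial\Sigma$ is the curve $\nabla h_K(\gamma')$.
\end{theo}

In particular $C=1/4\omega(K)$ in Question \ref{Q2}. Notice that no constraint, no sweepout and no embeddedness condition appears on the right-hand side of \eqref{eqmain}. The inequality $\le$ in \eqref{eqmain} comes from the following theorem, valid in every codimension.

\begin{theo}\label{theosweep}
Let $n\ge3$, let $K\subset\R^n$ be a convex body, let $\gamma$ be a closed curve with $A(\gamma)>0$, and let $c>L_K(\gamma)^2/4A(\gamma)$. There are a smooth manifold $M$ of dimension $n-2$, a convex open set $\Omega\supset K$ and a smooth map $F:M\times\D\to\R^n$ such that
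\begin{itemize}
\item[(i)] every $F(t,\cdot)$ is harmonic, with area less than $c$;
\item[(ii)] $F:F^{-1}(\Omega)\to\Omega$ is proper and has odd degree.
\end{itemize}
\end{theo}

We do not know whether this bound is optimal for every $K$ when $n\ge4$. Our proof of the reverse inequality is three-dimensional.

\medskip

The closest earlier work is that of Smyth \cite{Sm}. He built three free boundary minimal disks in any tetrahedron as conjugates of the Plateau solutions of quadrilaterals whose sides are normal to the faces. That correspondence between critical points is our starting point. It does not compare the quotient of an arbitrary curve with the width, and it does not say that a minimizer of the quotient gives a minimal surface. Indeed $A$ is not differentiable at a curve which bounds several least area disks. The proof of Theorem \ref{theomain} has three steps.

\medskip

\textbf{(1)} \emph{Every curve gives a sweepout} (Section \ref{secsweep}). We can assume that $\gamma$ is a polygon. We use the harmonic disks of Marx and Shiffman (see \cite{He}), whose boundaries lie on the lines of the polygon. Their energy is at least $A(\gamma)$, and their conjugates have boundaries on hyperplanes normal to the sides. When we rescale the conjugates so that these hyperplanes can enclose $K$, the lower bound on the energy becomes an \emph{upper} bound. A degree argument, in the spirit of the Knaster--Kuratowski--Mazurkiewicz lemma, selects a family of them that sweeps out $K$.

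\medskip

\textbf{(2)} \emph{The min-max surface gives an optimal curve} (Section \ref{secindex}). We show that for a surface of index one, the conjugate is a disk whose boundary has total curvature less than $4\pi$. It then minimizes area by Nitsche's theorem \cite{Ni}. The use of harmonic forms as test functions goes back to Ros \cite{Ro}, and was adapted to free boundaries in \cite{ACS,Sa}. We use them with a twisted boundary condition.

\medskip

\textbf{(3)} \emph{There are no other minimizers} (Section \ref{secproof}). We combine a first variation inequality, as in Almgren's work \cite{Al}, with a perturbation of $K$ which does not change the width.

\section{Sweepouts generated by a closed curve}\label{secsweep}

We denote by $E(U)=\frac12\int_\D|\nabla U|^2$ the energy, so that $\mathrm{Area}(U)\le E(U)$. Both $L_K(\gamma)$ and $A(\gamma)$ are invariant under reparametrization, and under translations of $\gamma$ and of $K$. We always assume that $0\in\mathrm{int}\,K$. The linear homotopy between two closed curves gives
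\begin{equation}\label{eqcont}
|A(\gamma)-A(\beta)|\le\frac12\int_{\Sp^1}|\gamma-\beta|\,\big(|\gamma'|+|\beta'|\big)\,d\theta.
\end{equation}
Thus $L_K$ and $A$ are continuous in $W^{1,1}$, and it suffices to prove Theorem \ref{theosweep} for a polygon in general position. We assume that its vertices $P_j$, $j\in\mathbb Z/m\mathbb Z$, affinely span $\R^n$, and that any four of them are affinely independent. We write
$$P_j-P_{j-1}=\ell_j\nu_j,\qquad \ell_j>0,\quad|\nu_j|=1,$$
and we let $D_j$ be the line through $P_{j-1}$ and $P_j$. No two of these lines are parallel, and two of them meet only if their indices are adjacent. Moreover
$$\sum_j\ell_j\nu_j=0\qquad\text{and}\qquad L_K(\gamma)=\sum_j\ell_jh_K(\nu_j).$$

\subsection{Harmonic disks with boundary on the lines of the polygon}

Let $\mathcal T$ be the manifold of $m$-tuples $t=(t_1,\dots,t_m)$ of distinct points of $\Sp^1$ in counterclockwise order. Let $I_j$ be the open arc from $t_{j-1}$ to $t_j$. We set
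$$\mathcal V_t=\{W\in H^1(\D,\R^n)\ ;\ W\in\R\nu_j\text{ a.e. on }I_j\text{ for all }j\}.$$

\begin{cl}\label{cldense}
The maps of $\mathcal V_t$ which are smooth on $\overline\D$ and vanish near the points $t_j$ are dense in $\mathcal V_t$. The same holds for any finite partition of $\Sp^1$ into arcs, with one direction given on each arc.
\end{cl}

\begin{proof}
Replacing $W$ by $W\min(1,R/|W|)$ with $R\to\infty$, we can assume that $W$ is bounded. Multiplying by logarithmic cut-off functions, we can assume that $W$ vanishes near the endpoints. By a partition of unity, we can then assume that its support meets only one arc $I_j$. The component along $\nu_j$ is unconstrained, and the other components belong to $H^1_0(\D)$. We approximate them separately.
\end{proof}

Let $\Gamma_t:\overline\D\to\R^n$ be a Lipschitz map which sends each $I_j$ onto $[P_{j-1},P_j]$ with constant speed. Then $\Gamma_t+\mathcal V_t$ is the space of $H^1$ maps that take values in $D_j$ on $I_j$ for all $j$. Since $\mathcal V_t$ contains no nonzero constant, $E$ has a unique minimizer $U_t$ in this space. It is harmonic. We set $d(t)=E(U_t)$.

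Let $Z_t$ be the harmonic map such that $Z_t+iU_t$ is holomorphic and $Z_t(0)=0$. Then $E(Z_t)=d(t)$. By the Cauchy--Riemann equations, for every Lipschitz map $W$,
\begin{equation}\label{eqCR}
\int_\D\langle\nabla U_t,\nabla W\rangle=\int_{\Sp^1}\langle Z_t,\partial_\theta W\rangle\,d\theta.
\end{equation}

\begin{cl}\label{clbasic}
The function $\langle Z_t,\nu_j\rangle$ is equal to a constant $c_j(t)$ on $I_j$, and
$$\sum_j\ell_jc_j(t)=2d(t),\qquad d(t)\ge A(\gamma).$$
The functions $d$, $c_j$ and $(t,z)\mapsto Z_t(z)$ are smooth on $\mathcal T$ and $\mathcal T\times\D$ respectively.
\end{cl}

\begin{proof}
The left-hand side of \eqref{eqCR} vanishes for $W\in\mathcal V_t$. Choosing $W=\psi\nu_j$ on $\Sp^1$, with $\psi\in\mathcal C^\infty_c(I_j)$, gives the first assertion. Since $U_t-\Gamma_t\in\mathcal V_t$, choosing $W=\Gamma_t$ gives $2d(t)=\sum_j\ell_jc_j(t)$.

Let $W\in\mathcal V_t$ be smooth. The linear homotopy between the boundary curves of $\Gamma_t+W$ and $\Gamma_t$ stays in the lines $D_j$, so it has zero area. Hence $A(\gamma)\le E(\Gamma_t+W)$. Claim \ref{cldense} then gives $A(\gamma)\le d(t)$.

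Now fix $t^0\in\mathcal T$, and let $\mathcal N$ be a union of small disks centered at the points $t_j^0$. For $t$ close to $t^0$, choose a smooth family of diffeomorphisms $\chi_t$ of $\overline\D$, equal to the identity outside $\mathcal N$, with $\chi_t(t^0_j)=t_j$. Then $U_t\circ\chi_t$ minimizes, in a fixed affine space, a coercive quadratic form whose coefficients are smooth in $t$. So it depends smoothly on $t$ in $H^1(\D)$, and $d$ is smooth. It follows that $U_t$ and $Z_t$ depend smoothly on $t$ in $H^1(\D\setminus\overline{\mathcal N})$. This gives the smoothness of $c_j$. By harmonicity, and since $\mathcal N$ is arbitrarily small, it also gives the smoothness of $Z_t(z)$.
\end{proof}

\subsection{Degenerating partitions}

\begin{cl}\label{cldeg}
Let $t^k\in\mathcal T$ be a sequence such that $\min_j|I_j(t^k)|\to0$ and $d(t^k)$ is bounded. Then $Z_{t^k}\to0$ in $L^2(\Sp^1)$.
\end{cl}

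\begin{proof}
Up to a subsequence, the points $t^k_j$ converge. Let $\mathcal J$ be the set of indices $j$ whose limiting arc $J_j$ has positive length. It is a nonempty proper subset of $\mathbb Z/m\mathbb Z$. We can also assume that $Z_{t^k}\to Z$ and $U_{t^k}-U_{t^k}(0)\to U$, weakly in $H^1(\D)$ and strongly in $L^2(\Sp^1)$. Then $Z+iU$ is holomorphic and $Z(0)=0$. For $j\in\mathcal J$, the function $\langle Z,\nu_j\rangle$ is constant on $J_j$, and the projection of $U_{t^k}(0)$ on $\nu_j^\perp$ is bounded.

Let $\mathcal V$ be the space of $H^1$ maps with values in $\R\nu_j$ on $J_j$ for all $j\in\mathcal J$. We first prove that
\begin{equation}\label{eqUP}
U-P\in\mathcal V\quad\text{for some }P\in\R^n.
\end{equation}
If $\mathcal J=\{j\}$, the projection of $U$ on $\nu_j^\perp$ is constant on $\Sp^1$, and \eqref{eqUP} holds.

Otherwise $U_{t^k}(0)$ is bounded, because the directions $\nu_j$ are pairwise independent. Adding a constant to $U$, we can assume that $U\in D_j$ on $J_j$ for all $j\in\mathcal J$. If $J_i$ and $J_j$ share an endpoint, then $D_i$ meets $D_j$. Indeed, if not, some linear form takes two different constant values on $D_i$ and $D_j$, whereas a function of $H^{1/2}(\Sp^1)$ has no jump. Since $\mathcal J$ is a proper subset, there are $i\neq j$ in $\mathcal J$, consecutive in the cyclic order of $\mathcal J$, with at least one collapsing arc between $I_i$ and $I_j$. These two indices must be adjacent, so they are adjacent on the other side. Hence $\mathcal J=\{i,j\}$, and \eqref{eqUP} holds with $\{P\}=D_i\cap D_j$.

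Formula \eqref{eqCR} holds for $(Z,U)$. With Claim \ref{cldense}, it shows that $\int_\D\langle\nabla U,\nabla W\rangle=0$ for all $W\in\mathcal V$. By \eqref{eqUP}, $U$ is constant. Therefore $Z=0$.
\end{proof}

\subsection{Proof of Theorem \ref{theosweep}}

We fix $L>L_K(\gamma)$ such that $L^2/4A(\gamma)<c$. We set
$$S_t=\frac{L}{2d(t)}Z_t,\qquad C(t)=\frac{L}{2d(t)}\big(c_1(t),\dots,c_m(t)\big).$$
By Claim \ref{clbasic}, $\langle S_t,\nu_j\rangle=C_j(t)$ on $I_j$, and
\begin{equation}\label{eqenergy}
E(S_t)=\frac{L^2}{4d(t)}\le\frac{L^2}{4A(\gamma)}<c.
\end{equation}
The map $C$ takes values in the hyperplane $\mathcal H=\{x\in\R^m;\ \sum_j\ell_jx_j=L\}$. It is invariant under rotations of $\Sp^1$. So it is defined on the open simplex $\Delta$ of all lengths $(|I_1|,\dots,|I_m|)$, which has the same dimension as $\mathcal H$. Let $\mathcal H_+$ be the set of points of $\mathcal H$ with positive coordinates.

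\medskip

\textbf{Step 1:} $C:\Delta\to\mathcal H$ is proper over $\mathcal H_+$, with odd degree.

\medskip

As $t\to\partial\Delta$, we have $S_t\to0$ in $L^2(\Sp^1)$. Along sequences such that $d(t)\to\infty$, this follows from \eqref{eqenergy} and $S_t(0)=0$. Along sequences such that $d(t)$ is bounded, it follows from Claim \ref{cldeg}. Let $j(t)$ be the index of a longest arc. Then
\begin{equation}\label{eqlongest}
|C_{j(t)}(t)|\le\Big(\frac m{2\pi}\Big)^{1/2}\|S_t\|_{L^2(\Sp^1)}\to0\qquad\text{as }t\to\partial\Delta.
\end{equation}
This proves properness over $\mathcal H_+$. Given $h\in\mathcal H_+$, we define $C^0:\Delta\to\mathcal H$ by
$$C^0_j(t)=h_j+\frac1{\ell_j}\Big(\frac{2\pi}m-|I_j|\Big).$$
This is the restriction of an affine isomorphism, and it takes the value $h$ exactly once. Near $\partial\Delta$, both $C_{j(t)}(t)$ and $C^0_{j(t)}(t)$ are smaller than $h_{j(t)}$, by \eqref{eqlongest} and because $|I_{j(t)}|>2\pi/m$. So the linear homotopy between $C$ and $C^0$ omits $h$ near $\partial\Delta$. The degree of $C$ at $h$ is thus odd.

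\medskip

\textbf{Step 2:} Conformal invariance.

\medskip

Let $\mathcal T_0\subset\mathcal T$ be the submanifold, of dimension $m-3$, obtained by fixing $t_1,t_2,t_3$. Let $\varphi_z(w)=\frac{w-z}{1-\bar zw}$. The M\"obius group of $\D$ acts simply transitively on counterclockwise triples. So $(t,z)\mapsto\varphi_z(t)$ induces a diffeomorphism $\mathcal T_0\times\D\to\Delta$. By conformal invariance of the energy, $d(\varphi_z(t))=d(t)$ and $S_{\varphi_z(t)}=S_t\circ\varphi_z^{-1}-S_t(z)$. Hence
\begin{equation}\label{eqequiv}
C(\varphi_z(t))=C(t)-\iota(S_t(z)),\qquad\text{where }\iota(a)=\big(\langle a,\nu_j\rangle\big)_j.
\end{equation}
The linear map $\iota:\R^n\to\R^m$ is injective, and its image is parallel to $\mathcal H$.

\medskip

\textbf{Step 3:} Construction of $F$.

\medskip

Let $\overline C:\mathcal T_0\to\mathcal H/\iota(\R^n)$ be the map induced by $C$. Its target has dimension $m-1-n$. Since $L>L_K(\gamma)$, the conditions $h_j>h_K(\nu_j)$ for all $j$ define a nonempty open subset of $\mathcal H_+$. By Sard's theorem, it contains a point $h$ whose class $\bar h$ is a regular value of $\overline C$. We set
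$$M=\overline C^{\,-1}(\bar h),\qquad\Omega=\{x\in\R^n\ ;\ \langle x,\nu_j\rangle<h_j\text{ for all }j\}.$$
Then $M$ is a manifold of dimension $n-2$, and $K\subset\Omega$. For $t\in M$ there is a unique $a(t)\in\R^n$ such that $C(t)+\iota(a(t))=h$, and it depends smoothly on $t$. We set
$$F(t,z)=S_t(z)+a(t).$$
Property (i) follows from \eqref{eqenergy}.

By \eqref{eqequiv}, the map $C$ is transverse to the affine subspace $h+\iota(\R^n)$, and the preimage of this subspace is $M\times\D$. On this preimage, $C=h-\iota\circ F$. Moreover $x\in\Omega$ if and only if $h-\iota(x)\in\mathcal H_+$. So $F$ is proper over $\Omega$ by Step 1. If $x\in\Omega$ is a regular value of $F$, then $h-\iota(x)$ is a regular value of $C$ with the same preimages. Their number is odd by Step 1. This proves (ii). \qed

\subsection{An upper bound for the width}\label{secwidth}

Let $K\subset\R^3$. We denote by $P(G;O)$ the perimeter of a set $G$ in an open set $O$. A \emph{sweepout} of $K$ is an $L^1$-continuous path $(G_s)_{s\in[0,1]}$ of sets of finite perimeter in $K$ such that $G_1=K\setminus G_0$ and
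$$\sup_{s,x}P\big(G_s;B_r(x)\cap\mathrm{int}\,K\big)\to0\qquad\text{as }r\to0.$$
The width is
$$\omega(K)=\inf_{(G_s)}\ \sup_s\ P(G_s;\mathrm{int}\,K).$$
This is the first term of the volume spectrum \cite{LMN}. It is nondecreasing under inclusion, and homogeneous of degree $2$.

\begin{prop}\label{propupper}
For every convex body $K\subset\R^3$ and every closed curve $\gamma$, we have $4\,\omega(K)A(\gamma)\le L_K(\gamma)^2$.
\end{prop}

\begin{proof}
We can assume that $A(\gamma)>0$. Let $c$, $M$ and $F$ be as in Theorem \ref{theosweep}. Replacing $M$ by a connected component on which the degree is odd, we can assume that $M$ is a circle or a line. The set $F^{-1}(K)$ is compact. Let $t:[0,1]\to M$ go once around the circle, or parametrize a segment whose interior contains the projection of $F^{-1}(K)$. We set $X_s=F(t(s),\cdot)$.

Let $G'_s$ be the set of points of $K$ having an odd number of preimages under $(\sigma,z)\mapsto X_\sigma(z)$ in $[0,s]\times\D$. By the area formula, $s\mapsto G'_s$ is $L^1$-continuous. Up to null sets, $G_0'=\emptyset$ and $G_1'=K$. In $\mathrm{int}\,K$, the boundary of $G'_s$ modulo $2$ is the sum of the cycles $X_s$ and $X_0$. The cycle $X_0$ bounds a set of finite perimeter $B\subset K$, because $K$ is convex. Let $G_s$ be the symmetric difference of $G_s'$ and $B$. Then $G_1=K\setminus G_0$, and for every open set $O\subset\mathrm{int}\,K$,
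$$P(G_s;O)\le\mathrm{Area}\big(X_{s\,|X_s^{-1}(O)}\big)<c.$$

The maps $X_s$ form a compact family in $\mathcal C^1$ on a closed disk which contains all the sets $X_s^{-1}(K)$. The Jacobian of each of them vanishes almost everywhere on the preimage of a point. So the area does not concentrate, and $(G_s)$ is a sweepout. We obtain $\omega(K)\le c$.
\end{proof}

\section{Free boundary minimal surfaces of index one}\label{secindex}

In this section $K\subset\R^3$ is smooth, with second fundamental form $\mathrm{II}$. We let $\Sigma$ be an oriented immersed free boundary minimal surface in $K$, with unit normal $N$ and area $|\Sigma|$. We aim at proving the following proposition.

\begin{prop}\label{propindex}
If $\Sigma$ has Morse index one, then $\Sigma$ is a disk and
$$A(\gamma_\Sigma)=|\Sigma|,\qquad L_K(\gamma_\Sigma)=2|\Sigma|.$$
\end{prop}

Let $e$ be the unit tangent of $\partial\Sigma$ such that $(\nu,e)$ is direct. We set
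$$\kappa=\mathrm{II}(e,e),\qquad\tau=\mathrm{II}(e,N),\qquad q=\mathrm{II}(N,N),\qquad H=\kappa+q.$$
Then $\kappa>0$ and $\kappa q>\tau^2$. Primes denote derivatives with respect to the arclength of $\partial\Sigma$. For some function $\alpha$,
\begin{equation}\label{eqframe}
e'=-\kappa\nu+\alpha N,\qquad\nu'=\kappa e+\tau N,\qquad N'=-\alpha e-\tau\nu.
\end{equation}
Since $dN$ is symmetric and trace free, we also have $\partial_\nu N=\alpha\nu-\tau e$. The index is that of the quadratic form
$$Q(v)=\int_\Sigma\big(|\nabla v|^2-|dN|^2v^2\big)-\int_{\partial\Sigma}qv^2.$$
It is at least one, because $Q(1)<0$.

\subsection{Test functions given by holomorphic forms}

Let $g$ be the genus of $\Sigma$ and let $\partial_1,\dots,\partial_k$ be its boundary components. We define integers $w_i\ge0$ by
$$2\pi w_i<\int_{\partial_i}H\le2\pi(w_i+1).$$

\begin{cl}\label{clforms}
If $\Sigma$ has index one, then $g+k-1+\sum_iw_i\le1$.
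\end{cl}

\begin{proof}
Let $\Theta$ be a holomorphic $1$-form on $\Sigma$, smooth up to the boundary. Let $Y$ be the vector field dual to $\mathrm{Re}\,\Theta$, so that $\nabla Y$ is symmetric and trace free. We also view $Y=(Y_1,Y_2,Y_3)$ as a map into $\R^3$. Then $|dY|^2=|\nabla Y|^2+\frac12|dN|^2|Y|^2$. The Gauss curvature is $-\frac12|dN|^2$, so Bochner's formula gives
$$|dY|^2-|dN|^2|Y|^2=\tfrac12\,\mathrm{div}\,\nabla|Y|^2.$$
On the boundary we write $Y=ye+\phi\nu$, so that $\Theta(e)=y+i\phi$. By \eqref{eqframe},
$$\nabla_eY=(y'+\kappa\phi)e+(\phi'-\kappa y)\nu,\qquad\text{hence}\qquad\nabla_\nu Y=(\phi'-\kappa y)e-(y'+\kappa\phi)\nu.$$
We obtain
\begin{equation}\label{eqtrace}
\sum_{l=1}^3Q(Y_l)=\int_{\partial\Sigma}\big(y\phi'-\phi y'-H|Y|^2\big).
\end{equation}

Choose $\vartheta:\partial\Sigma\to\R/2\pi\mathbb Z$ such that $\vartheta'=2\pi w_iH/\int_{\partial_i}H$ on $\partial_i$. Then $\vartheta'<H$. Consider the real linear operator
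$$\Theta\mapsto\mathrm{Im}\big(e^{-i\vartheta}\Theta(e)\big)$$
from holomorphic forms to functions on $\partial\Sigma$. By the Riemann--Roch theorem for surfaces with boundary \cite[Theorem C.1.10]{MS}, it is Fredholm, of index $\chi(\Sigma)+\mu$. Here $\mu=-2\chi(\Sigma)+2\sum_iw_i$ is the Maslov index of the boundary condition. Let $\mathcal W$ be the space of forms whose image is constant on each $\partial_i$. Then
$$\dim\mathcal W\ge-\chi(\Sigma)+2\sum_iw_i+k=2\Big(g+k-1+\sum_iw_i\Big).$$

For $\Theta\in\mathcal W$ we have $y+i\phi=e^{i\vartheta}(f+ib)$, where $f$ is real and $b$ is real and locally constant. Then $y\phi'-\phi y'=\vartheta'|Y|^2-bf'$. By \eqref{eqtrace},
$$\sum_{l=1}^3Q(Y_l)=\int_{\partial\Sigma}(\vartheta'-H)|Y|^2<0\qquad\text{if }\Theta\neq0.$$
If $\dim\mathcal W\ge4$, we can choose $\Theta\neq0$ such that $Y_1,Y_2,Y_3$ are orthogonal to the first eigenfunction of $Q$. This is impossible if the index is one. So $\dim\mathcal W\le3$, and the claim follows.
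\end{proof}

\subsection{Test functions given by translations and dilations}

\begin{cl}\label{clwirt}
If $k\le2$ and $\int_{\partial_i}\kappa<2\pi$ for all $i$, then $\Sigma$ has index at least two.
\end{cl}

\begin{proof}
For $(\lambda,a)\in\R\times\R^3$ we set $X=\lambda x+a$, where $x$ is the position vector. Then $v=\langle X,N\rangle$ is a Jacobi field. On the boundary we write $X=ye+\phi\nu+vN$. By \eqref{eqframe},
$$\partial_\nu v=\alpha\phi-\tau y,\qquad\phi'=\kappa y+\tau v,\qquad y'=\lambda-\kappa\phi+\alpha v.$$
Therefore $Q(v)=\int_{\partial\Sigma}(\alpha v\phi-\tau vy-qv^2)$. We eliminate $\alpha$ by using $\int_{\partial\Sigma}(y\phi)'=0$. We also have $\int_{\partial\Sigma}\phi=\int_\Sigma\mathrm{div}_\Sigma X=2\lambda|\Sigma|$. This gives
\begin{equation}\label{eqQv}
Q(v)=\int_{\partial\Sigma}\Big(\kappa\phi^2-\frac{(\phi')^2}\kappa\Big)-\int_{\partial\Sigma}\Big(q-\frac{\tau^2}\kappa\Big)v^2-2\lambda^2|\Sigma|.
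\end{equation}

The $k$ conditions $\int_{\partial_i}\kappa\phi=0$ define a space of pairs $(\lambda,a)$ of dimension at least two. For the length element $\kappa\,ds$, each $\partial_i$ is a circle of length less than $2\pi$. By Wirtinger's inequality, the first term of \eqref{eqQv} is nonpositive on this space, and it vanishes only if $\phi=0$. Hence $Q(v)\le0$. If $Q(v)=0$, then $\lambda=0$ and $\phi=v=0$ on $\partial\Sigma$. Then $\kappa y=\phi'-\tau v=0$, so that $a=0$. Thus $Q$ is negative definite on a space of dimension two.
\end{proof}

\subsection{Proof of Proposition \ref{propindex}}

If $\Sigma$ is not a disk, then $g+k-1\ge1$. Claim \ref{clforms} gives $k\le2$ and $w_i=0$ for all $i$. So $\int_{\partial_i}\kappa<\int_{\partial_i}H\le2\pi$, and Claim \ref{clwirt} gives a contradiction.

Thus $\Sigma$ is a disk, and Claim \ref{clforms} gives $w_1\le1$. Since $\tau^2<\kappa q$, the total curvature of $\gamma_\Sigma$ is
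\begin{equation}\label{eq4pi}
\int_{\partial\Sigma}|\nu'|=\int_{\partial\Sigma}\sqrt{\kappa^2+\tau^2}<\int_{\partial\Sigma}H\le4\pi.
\end{equation}
Since $h_K(\nu)=\langle x,\nu\rangle$ on $\partial\Sigma$, we also have
\begin{equation}\label{eqL}
L_K(\gamma_\Sigma)=\int_{\partial\Sigma}\langle x,\nu\rangle=2|\Sigma|.
\end{equation}

Let $u:\overline\D\to\R^3$ be a conformal parametrization of $\Sigma$, and let $u^*$ be such that $u+iu^*$ is holomorphic. Then $u^*$ is a smooth minimal immersion of $\overline\D$, of area $|\Sigma|$. On $\Sp^1$ we have $\partial_\theta u^*=\partial_ru=|\partial_\theta u|\,\nu$, so its boundary curve is $\gamma_\Sigma$. By \eqref{eq4pi}, for $r<1$ close to $1$, the regular analytic curve $\gamma_r(\theta)=u^*(re^{i\theta})$ has total curvature less than $4\pi$.

We check that $u^*$ is injective in $\D$, following \cite{EWW}. Assume that a point $p$ has two preimages. Choose $r$ close to $1$ such that they both lie in $r\D$ and $p\notin\gamma_r$. The function $\log|u^*-p|$ is subharmonic, and its Laplacian has mass $2\pi$ at each preimage of $p$. Its flux through $r\Sp^1$ is thus at least $4\pi$. This flux is at most the length of the spherical curve $(\gamma_r-p)/|\gamma_r-p|$. By Crofton's formula and Rolle's theorem, this length is at most the total curvature of $\gamma_r$. This is a contradiction.

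So $\gamma_r$ is a Jordan curve. Nitsche's theorem \cite{Ni} states that a regular analytic Jordan curve in $\R^3$ of total curvature at most $4\pi$ bounds exactly one minimal disk. Therefore $u^*_{|r\D}$ is the Douglas--Rad\'o solution for $\gamma_r$, and its area is $A(\gamma_r)$. Letting $r\to1$ and using \eqref{eqcont}, we get $A(\gamma_\Sigma)=|\Sigma|$. \qed

\section{Proof of Theorem \ref{theomain}}\label{secproof}

We denote by $\mathcal I(K)$ the infimum of $L_K(\gamma)^2/4A(\gamma)$. We use two results of min-max theory, for a smooth convex body $K\subset\R^3$.
\begin{itemize}
\item[(a)] (Li--Zhou \cite{LZ}, Guang--Li--Wang--Zhou \cite{GLWZ}.) The width $\omega(K)$ is a sum, with positive integer coefficients, of areas of embedded free boundary minimal surfaces, the sum of whose indices is at most one.
\item[(b)] (Wang \cite[Theorem 1.1]{Wa}.) Among the orientable embedded free boundary minimal surfaces in $K$, the least area is attained by a surface of index one.
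\end{itemize}
By strict convexity these surfaces are properly embedded. A properly embedded surface separates $K$, so it is orientable.

\subsection{The value of the minimum}\label{secvalue}

Assume first that $K$ is smooth. By Propositions \ref{propindex} and \ref{propupper}, every surface $\Sigma$ of index one is a disk and satisfies
$$|\Sigma|=\frac{L_K(\gamma_\Sigma)^2}{4A(\gamma_\Sigma)}\ge\mathcal I(K)\ge\omega(K).$$
By (a), there is an embedded one with $|\Sigma|\le\omega(K)$. Hence $\mathcal I(K)=\omega(K)$. By (b), this number is also the least area of an embedded free boundary minimal surface in $K$.

Now let $K$ be arbitrary. For every $\eps>0$ there is a smooth body between $K$ and $(1+\eps)K$. Both $\mathcal I$ and $\omega$ are monotone and homogeneous of degree $2$. So $\mathcal I(K)=\omega(K)$.

To see that the infimum is attained, take a minimizing sequence of curves through the origin, with constant speed and Euclidean length $1$. Then $L_K$ is bounded below by a positive constant, and so is $A$. A subsequence converges uniformly. The functional $L_K$ is lower semicontinuous by convexity of $h_K$, and $A$ passes to the limit by \eqref{eqcont}. The limit is a minimizer. This proves \eqref{eqmain}.

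\subsection{The minimizers}

From now on $K$ is smooth. We write $\omega=\omega(K)$. The map $\nabla h_K:\Sp^2\to\partial K$ is the inverse of the Gauss map $\nu_K$. By a \emph{least area surface} we mean an embedded free boundary minimal surface of area $\omega$.

\begin{cl}\label{clloc}
Let $\mathcal Z\subset\Sp^2$ be closed. Assume that the unit tangent of some minimizer belongs to $\mathcal Z$ almost everywhere, or that the conormal of some least area surface takes values in $\mathcal Z$. Then there is a least area surface $\Sigma$ which is a disk, satisfies $A(\gamma_\Sigma)=|\Sigma|$, and whose conormal takes values in $\mathcal Z$.
\end{cl}

\begin{proof}
Let $f\ge0$ be a smooth function on $\Sp^2$ with zero set $\mathcal Z$, extended as a homogeneous function of degree one. For small $\eps>0$, $h_K+\eps f$ is the support function of a smooth body $K'\supset K$. On $\mathcal Z$ we have $h_{K'}=h_K$ and $\nabla h_{K'}=\nabla h_K$.

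In the first case, the given minimizer has the same quotient for $K$ and $K'$. In the second case, the given surface is also a free boundary minimal surface in $K'$. In both cases, Section \ref{secvalue} gives $\omega(K')\le\omega$. So $\omega(K')=\omega$ by monotonicity.

Let $\Sigma$ be an embedded disk of index one and area $\omega$ in $K'$. It satisfies $A(\gamma_\Sigma)=|\Sigma|$, and
$$\omega=\frac{L_{K'}(\gamma_\Sigma)^2}{4A(\gamma_\Sigma)}\ge\frac{L_K(\gamma_\Sigma)^2}{4A(\gamma_\Sigma)}\ge\omega.$$
Hence $\int_{\partial\Sigma}f(\nu)=0$, and $\nu$ takes values in $\mathcal Z$. Then $x=\nabla h_{K'}(\nu)=\nabla h_K(\nu)$ along $\partial\Sigma$. Since $\Sigma$ lies in the convex hull of its boundary, it is a free boundary minimal surface in $K$.
\end{proof}

\textbf{Step 1:} Every least area surface $\Sigma_0$ is a disk whose conjugate curve is a minimizer.

\medskip

We apply Claim \ref{clloc} with $\mathcal Z=\nu_K(\partial\Sigma_0)$. It gives a disk $\Sigma$ with $\partial\Sigma\subset\partial\Sigma_0$, and the two surfaces have the same conormal along $\partial\Sigma$. Near a point of $\partial\Sigma$, they are two minimal graphs with the same Cauchy data along an arc. By unique continuation, $\Sigma=\Sigma_0$. By \eqref{eqL}, the quotient of $\gamma_\Sigma$ is $|\Sigma|=\omega$.

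\medskip

\textbf{Step 2:} Let $\gamma$ be a minimizer, dilated so that $L_K(\gamma)=2\omega$ and parametrized by arclength. Then $u=\nabla h_K(\gamma')$ agrees almost everywhere with a $1$-Lipschitz closed curve in $\partial K$.

\medskip

We have $A(\gamma)=\omega$. Let $V$ be a smooth periodic vector field. By \eqref{eqmain} and \eqref{eqcont}, as $\eps\to0^+$,
$$L_K(\gamma+\eps V)^2\ge4\omega A(\gamma+\eps V)\ge4\omega\Big(\omega-\eps\int|V|\,ds\Big)-O(\eps^2).$$
Since $|\gamma'|=1$ and $h_K$ is smooth away from the origin, the left-hand side is
$$4\omega^2+4\omega\eps\int\langle u,V'\rangle\,ds+O(\eps^2).$$
So $\int\langle u,V'\rangle\ge-\int|V|$ for all $V$. This means that $|u'|\le1$ in the sense of distributions.

\medskip

\textbf{Step 3:} $\gamma$ is the conjugate curve of a least area disk.

\medskip

We have $\gamma'=\nu_K(u)$. We apply Claim \ref{clloc} with $\mathcal Z$ equal to the image of $\nu_K\circ u$. It gives a least area disk $\Sigma$ whose boundary is contained in the image of $u$. The function $\rho(x)=\langle x,\nu_K(x)\rangle$ is positive on $\partial K$. By Step 2, the area formula and \eqref{eqL},
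$$2\omega=L_K(\gamma)=\int\rho(u)\,ds\ge\int\rho(u)|u'|\,ds\ge\int_{\partial\Sigma}\rho=2\omega.$$
So all these inequalities are equalities. The curve $u$ has unit speed, its image is the Jordan curve $\partial\Sigma$, and almost every point of $\partial\Sigma$ has exactly one preimage. Therefore $u$ is an arclength parametrization of $\partial\Sigma$. We orient $\Sigma$ accordingly. Then $\gamma'=\nu_K(u)$ says that $\gamma=\gamma_\Sigma$ up to a translation. This completes the proof of Theorem \ref{theomain}. \qed

\subsection{Some consequences}

Formula \eqref{eqmain} can be read in both directions.

\subsubsection{From widths to isoperimetric inequalities}
The cube $[-1,1]^3$ has width $4$. Indeed, it is swept out by parallel squares. Conversely, every sweepout contains a set of half volume, whose relative perimeter is at least $4$ by Hadwiger's theorem \cite{Ha}. Therefore every closed curve in $\R^3$ satisfies
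$$16\,A(\gamma)\le\Big(\int\big(|\gamma_1'|+|\gamma_2'|+|\gamma_3'|\big)\Big)^2,$$
with equality for squares with sides parallel to the axes.

\subsubsection{From curves to widths}
For an ellipsoid with semi-axes $a_1\le a_2\le a_3$, the number $L_K(\gamma)$ is the Euclidean length of the image of $\gamma$ under $\mathrm{diag}(a_1,a_2,a_3)$. This map multiplies areas by at least $a_1a_2$. By the Euclidean isoperimetric inequality, the minimum in \eqref{eqmain} is $\pi a_1a_2$, and it is attained by an ellipse.

For a general body, \eqref{eqmain} writes $\sqrt{\omega(K)}$ as a minimum of linear functions of $h_K$. As for symplectic capacities \cite{AO}, it follows that $\sqrt\omega$ is superadditive under Minkowski sums.

\subsubsection{Higher codimension}
In $\R^{2d}$, Clarke's principle gives the Ekeland--Hofer--Zehnder capacity of $K$ as the minimum of $L_K(\gamma)^2/4\mathcal A(\gamma)$, where $\mathcal A(\gamma)>0$ is the symplectic area enclosed by $\gamma$ \cite{Cl,AO}. By Wirtinger's inequality for the symplectic form, $\mathcal A\le A$. So for $d\ge2$ and every $c$ larger than this capacity, Theorem \ref{theosweep} sweeps out $K$ by harmonic disks of area less than $c$.

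\end{document}
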